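\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}

\newcommand{\kk}{\mathbf{k}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\pnk}{\mathbb{P}^{n_1}\times\cdots\times\mathbb{P}^{n_k}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\Y}{\mathbb{Y}}
\newcommand{\Ix}{I_{\X}}
\newcommand{\bi}{\underline{i}}
\newcommand{\bj}{\underline{j}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\W}{\mathcal{W}}

\begin{document}

\title[On the Ideal Generation Conjecture]{On the Ideal Generation Conjecture for points in projective and multi-projective space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{general points, Ideal Generation Conjecture, multi-projective space}
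\subjclass[2020]{13D02, 13D40, 14N05}

\begin{abstract}
We prove the Ideal Generation Conjecture in characteristic zero: for all $s>n$, the ideal of $s$ general points in $\pr^n$ has the expected number of generators. For general points in $\pnk$, we show that multiplying an initial piece of the ideal by the variables of any one factor is a map of maximal rank. We deduce that Van Tuyl's lower bound $v(s;n_1,\ldots,n_k)$ counts the generators correctly outside an explicit set of nearly balanced degrees. If at most one factor is a line, the bound is attained for a set of integers $s$ of density one. It is never attained by $2n+1$ points in generic position in $\pr^1\times\pr^n\times\pr^n$.
\end{abstract}

\maketitle

\section*{Introduction}

In this paper we count the generators of the ideal of a general set of points in $\pr^n$, and we carry part of the answer over to $\pnk$.

Let $\X$ be a general set of $s>n$ points in $\pr^n$, and let $d$ be the least integer with $\binom{n+d}{n}>s$. The ideal $\Ix\subseteq R=\kk[x_0,\ldots,x_n]$ is generated in degrees $d$ and $d+1$. The Ideal Generation Conjecture (IGC), which goes back to Geramita and Orecchia \cite{GO}, asserts that the map $R_1\otimes(\Ix)_d\to(\Ix)_{d+1}$ has maximal rank. Equivalently, the minimal number of generators of $\Ix$ is
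\begin{equation}\label{igc}
\nu(\Ix)=\binom{n+d}{n}-s+\max\left\{0,\ ns-d\binom{n+d}{d+1}\right\}.
\end{equation}
This is known for $n=2$ \cite{GM}, $n=3$ \cite{B} and $n=4$ \cite{W}, for $s$ very large compared with $n$ \cite{HS}, and by computer in finite ranges \cite{GKT}. The IGC is one end of the Minimal Resolution Conjecture. That conjecture is false in general \cite{EP}, although its other end was proved by Lauze \cite{L}. Maingi \cite{M} has claimed the maximal rank statement for the cotangent bundle which underlies the IGC. We have not been able to check that paper, the later work \cite{GKT} lists the IGC as open, and nothing below depends on it.

Van Tuyl \cite{VT} proved a lower bound $\nu(\Ix)\geq v(s;n_1,\ldots,n_k)$ for points in generic position in $\pnk$. For $k=1$ his bound is the right side of \eqref{igc}. Using the work of Giuffrida, Maggioni and Ragusa \cite{GMR}, he showed that it is attained in $\pr^1\times\pr^1$. He also showed that it is not attained by three points in $(\pr^1)^3$, and asked when equality holds. A related conjecture for $\pr^1\times\pr^2$ appears in \cite{BB}.

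In Sections 2 and 3 we prove the IGC for all $n$ and $s$ (Theorem \ref{main} and Corollary \ref{igccor}). Section 2 treats $d=2$. There we specialize points to a subspace of codimension three, as Brambilla and Ottaviani \cite{BO} do for double points and cubics. Section 3 treats $d\geq3$ by the Horace method, which was applied to such bundles in \cite{HS,L}. The usual obstacle is that the points placed on a hyperplane cannot impose exactly the right number of conditions there. We allow up to $n-2$ conditions to be wasted, and recover them as follows. If the IGC fails, then a linear syzygy, viewed as a differential form, has degenerate zeros at all of the points. This is an analogue of the contact loci of Terracini and of Chiantini and Ciliberto \cite{CC}. Degeneracy survives specialization, and it imposes enough further conditions to make up for the waste.

In Section 4 we pass to $\pnk$. We show that each of the maps $R_{e_l}\otimes(\Ix)_{\bi}\to(\Ix)_{\bi+e_l}$ studied in \cite{VT} has maximal rank (Theorem \ref{multi}). Thus inequality (1) of \cite{VT} is an equality for general points.

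In Section 5 we consider the degrees in which several of these maps meet. Here our answer is incomplete. We show that the expected count can fail only when the dimensions of the source and target differ by at most a constant, and that the error is then bounded (Theorem \ref{window}). If at most one $n_l$ equals $1$, it follows that $\nu(\Ix)=v(s;n_1,\ldots,n_k)$ for a set of $s$ of density one. Finally, we prove that equality fails for $2n+1$ points in $\pr^1\times\pr^n\times\pr^n$ for every $n$, which answers the first part of \cite[Question 5.8]{VT}. We do not decide whether there are further exceptions.

\section{Preliminaries}

Throughout, $\kk$ is an algebraically closed field of characteristic zero, and $a_+:=\max\{a,0\}$. Let $R$ be the $\mathbb{N}^k$-graded coordinate ring of $\pnk$, let $e_1,\ldots,e_k$ be the standard basis of $\mathbb{N}^k$, and put $N(\bi):=\dim R_{\bi}$. This number is $0$ if $\bi$ has a negative entry. A set $\X$ of $s$ points is in \emph{generic position} if $\dim(\Ix)_{\bi}=(N(\bi)-s)_+$ for all $\bi$. A general set has this property \cite[Theorem 3.2]{VT}.

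Let $\X$ be in generic position, with $s>\max\{n_1,\ldots,n_k\}$. Let $\D$ be the set of minimal degrees $\bi$ with $N(\bi)>s$. Put $L_{\bj}:=\{l \mid N(\bj-e_l)>s\}$. Let $\DD$ be the set of $\bj$ such that $L_{\bj}\neq\emptyset$ and $N(\bj-e_l-e_h)\leq s$ for all $l,h$. If $\bj\in\DD$ and $l\in L_{\bj}$, then $\bj-e_l\in\D$. For $\bj\in\DD$ consider the multiplication map
\[
\Psi_{\bj}:\bigoplus_{l\in L_{\bj}}R_{e_l}\otimes(\Ix)_{\bj-e_l}\longrightarrow(\Ix)_{\bj}.
\]
Let $\beta_{\bj}$ be the dimension of its cokernel, and let
\[
\chi_{\bj}:=N(\bj)-s-\sum_{l\in L_{\bj}}(n_l+1)\bigl(N(\bj-e_l)-s\bigr)
\]
be the dimension of its target minus that of its source.

\begin{theorem}[{\cite[Theorems 4.2 and 5.2]{VT}}]\label{vt}
With this notation,
\[
\nu(\Ix)=\sum_{\bi\in\D}(N(\bi)-s)+\sum_{\bj\in\DD}\beta_{\bj}\ \geq\
\sum_{\bi\in\D}(N(\bi)-s)+\sum_{\bj\in\DD}(\chi_{\bj})_+=:v(s;n_1,\ldots,n_k).
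\]
\end{theorem}

Let $\V$ be a finite dimensional space of sections of a vector bundle of rank $r$ on an irreducible variety. For an $s$-tuple $\X$ of points, $\V(\X)$ denotes the space of sections in $\V$ that vanish on $\X$. Its dimension is upper semicontinuous in $\X$ and is at least $(\dim\V-rs)_+$. We say that $\V$ \emph{interpolates} if equality holds for every $s$ and general $\X$. To prove this, it suffices to exhibit one $\X$ with equality for $s=\lfloor\dim\V/r\rfloor$ and one for $s=\lceil\dim\V/r\rceil$. Sections of a line bundle always interpolate, and more is true.

\begin{lemma}\label{cone}
Suppose $r=1$, and let $\Sigma\subseteq\V$ be a closed cone. For general $\X$ with $s$ points, $\dim(\Sigma\cap\V(\X))\leq(\dim\Sigma-s)_+$.
\end{lemma}

\begin{proof}
Pick a nonzero section in each positive dimensional component of $\Sigma$, and a point where none of these sections vanishes. Vanishing at that point lowers the dimension of each such component. Repeat this $s$ times, and use the semicontinuity of fibre dimension for projective morphisms.
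\end{proof}

We write a linear syzygy of forms of degree $d$ on $\pr^n$ as a differential form:
\[
E_{n,d}:=\Bigl\{\sigma=\sum_{j=0}^nf_j\,dx_j \Bigm| \deg f_j=d,\ \sum_{j=0}^nx_jf_j=0\Bigr\}=H^0(\pr^n,\Omega(d+1)).
\]
The bundle has rank $n$, and
\[
\dim E_{n,d}=n\,c(n,d),\qquad\text{where}\quad c(n,d):=\frac{d}{d+1}\binom{n+d}{n}.
\]
The form $\sigma$ vanishes at a point when all the $f_j$ do. Hence $E_{n,d}(\X)$ is the kernel of $R_1\otimes(\Ix)_d\to(\Ix)_{d+1}$. By the \emph{restriction} of $\sigma$ to a linear subspace $\pr^m$ we mean its pull-back, which lies in $E_{m,d}$. We have $E_{0,d}=0$. The space $E_{1,d}$ consists of the forms $h\cdot(x_1dx_0-x_0dx_1)$ with $\deg h=d-1$, so it interpolates.

\section{On linear syzygies of quadrics}

We show that $E_{n,2}$ interpolates. Here $c(n,2)=(n+1)(n+2)/3$. If $\X$ consists of four points of $\pr^2$, no three collinear, then $\Ix$ is generated by two coprime conics, so $E_{2,2}(\X)=0$. This settles $n\leq2$.

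Now let $n=m+2$ with $m\geq1$, and use coordinates $x_1,\ldots,x_m,y_0,y_1,y_2$. Put $\Pi:=\{y=0\}\cong\pr^{n-3}$ and $\Pi':=\{x=0\}\cong\pr^2$. In $\Pi'$ fix a smooth conic $Q(y)=0$ and general lines $\ell_1(y)=0,\ldots,\ell_m(y)=0$. Let $O_i$ be a point where the $i$th line meets the conic. Let $z_i(y)$ be a linear form that vanishes at $O_i$ and is independent of $\ell_i$. Then $Q\equiv z_ib_i\pmod{\ell_i}$ for a linear form $b_i(y)$ independent of $\ell_i$. The line
\[
\Gamma_i:=\{\ell_i=0,\ x_i+z_i=0,\ x_h=0\text{ for }h\neq i\}
\]
meets $\Pi'$ in $O_i$, and it lies on the quadric $\widetilde Q:=Q+\sum_hx_hb_h$.

Let $\X''$ consist of four general points of the conic and two general points of each $\Gamma_i$. Then $|\X''|=2m+4=c(n,2)-c(n-3,2)$.

\begin{lemma}\label{shape}
The space of $\sigma\in E_{n,2}(\X'')$ whose restriction to $\Pi$ is zero embeds linearly in the space of tuples $(\lambda_0,\ldots,\lambda_m)$ of linear forms in $x$, in such a way that if $\sigma$ vanishes at $p\in\Pi$, then
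\begin{equation}\label{cond}
\lambda_0(p)\sum_{i=1}^m x_i(p)b_i+\sum_{i=1}^m\lambda_i(p)x_i(p)\ell_i=0\quad\text{as a linear form in $y$.}
\end{equation}
\end{lemma}

\begin{proof}
Write $\sigma=\sum f_i\,dx_i+\sum g_j\,dy_j$. By hypothesis each $f_i$ lies in $(y_0,y_1,y_2)$. The restrictions of $\sigma$ to $\Pi'$ and to $\Gamma_i$ are zero, by the cases $n=2$ and $n=1$. The span of $\Pi'$ and $\Gamma_i$ contains the $i$th coordinate point of $\Pi$, so $f_i(O_i)=0$. Thus $f_i|_{\Pi'}$ vanishes at five points of the conic, and equals $\theta_iQ$ for some $\theta_i\in\kk$. It follows that $f_i-\theta_i\widetilde Q=\sum_hx_hu_{ih}(y)$ with $u_{ih}$ linear. Evaluating at the two points on $\Gamma_h$ gives $u_{ih}=\theta_{ih}\ell_h$ with $\theta_{ih}\in\kk$.

Put $\lambda_0:=\sum_i\theta_ix_i$ and $\lambda_h:=\sum_i\theta_{ih}x_i$. The part of the identity $\sum x_if_i+\sum y_jg_j=0$ that is linear in $y$ reads
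\[
\lambda_0\sum_hx_hb_h+\sum_h\lambda_hx_h\ell_h=-\sum_jy_j\,g_j(x,0).
\]
This gives \eqref{cond}.

If all the $\lambda_h$ are zero, then so are all the $f_i$. Then $g=(g_0,g_1,g_2)$ is a Koszul syzygy of $y$ which vanishes on $\Pi'$. Hence $g=\sum_hx_h\,(y\times w_h)$, where $w_h\in\kk^3$ and $\times$ is the cross product. The two points on $\Gamma_h$ have $x_h\neq0$ and independent vectors $y$. So $w_h=0$ for all $h$, and $\sigma=0$.
\end{proof}

\begin{lemma}\label{blocks}
Let $c':=m(m+1)/3$, and let $\X'$ be a general set of $s'$ points of $\Pi$, where $s'\in\{\lfloor c'\rfloor,\lceil c'\rceil\}$. The tuples $(\lambda_0,\ldots,\lambda_m)$ that satisfy \eqref{cond} for all $p\in\X'$ form a space of dimension at most $3(c'-s')_+$.
\end{lemma}

\begin{proof}
The bound is $0$, except that it is $2$ when $m\equiv1\pmod 3$ and $s'=\lfloor c'\rfloor$. If $m=1$, the tuples form a space of dimension $2$, and the point $\Pi$ kills it because $b_1$ and $\ell_1$ are independent. Let $m\geq2$. By semicontinuity it suffices to find one suitable $\X'$.

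Partition $\{1,\ldots,m\}$ into blocks of size three and at most two blocks of size two. For a set $A$ of indices, let $\Pi_A\subseteq\Pi$ be the subspace with coordinates $x_i$, $i\in A$. Take $|A|(|A|+1)/3$ general points of $\Pi_A$ for each block $A$, and $2|A||B|/3$ general points of $\Pi_{A\cup B}$ for each pair of blocks. These numbers add up to $c'$. The only one that is not an integer is $8/3$, for a pair of blocks of size two. We replace it by $2$ or $3$, so as to obtain $s'$ points. For $i\neq j$ let $P_{ij}$ be the point $\ell_i=\ell_j=0$ of $\Pi'$. It is not on the conic, so $b_i(P_{ij})\neq0$.

\emph{Step 1.} We show that, for each block $A$, the forms $\lambda_0$ and $\lambda_i$ with $i\in A$ vanish on $\Pi_A$.

Suppose $A=\{1,2\}$. For general $x$ the forms $x_1b_1+x_2b_2$, $\ell_1$, $\ell_2$ are independent. So $\lambda_0,\lambda_1,\lambda_2$ vanish at two points of the line $\Pi_A$, as required.

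Suppose $A=\{1,2,3\}$, and write $\sum_{i\in A}x_ib_i=\sum_{i\in A}\mu_i(x)\ell_i$. Evaluating at $P_{23},P_{13},P_{12}$ shows that no $\mu_i$ is a multiple of $x_i$. Hence the four components of $\xi:=(1,-\mu_1/x_1,-\mu_2/x_2,-\mu_3/x_3)$ are linearly independent functions, and the values of $\xi$ at four general points are independent vectors. At each of our four points, \eqref{cond} says that $(\lambda_0,\ldots,\lambda_3)(p)=\lambda_0(p)\xi(p)$. The coordinate vectors of the four points satisfy a linear relation with nonzero coefficients, and the values of the linear forms $\lambda_i$ satisfy the same relation. So $\lambda_0(p)=0$ at all four points. Then $\lambda_0,\ldots,\lambda_3$ vanish at these points, and hence on $\Pi_A$.

\emph{Step 2.} By Step 1, $\lambda_0=0$ and $\lambda_h=\sum_i\theta_{ih}x_i$, where $\theta_{ih}=0$ if $i$ and $h$ lie in the same block. The remaining conditions split according to pairs of blocks $A,B$. They say that
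\[
T:=\sum_{i\in A,\,j\in B}x_ix_j\,(\theta_{ji}\ell_i+\theta_{ij}\ell_j)
\]
vanishes at the points chosen on $\Pi_{A\cup B}$. Note that $T$ determines the $\theta$'s which occur in it.

Let $q_a=\sum q_{a,ij}x_ix_j$, for $1\leq a\leq\rho$, be a basis of the bilinear forms that vanish at these points. For blocks of sizes $(3,3)$, $(3,2)$ and $(2,2)$ we have, respectively, $\rho=3$, $\rho=2$ and $\rho\in\{2,1\}$. Then $T=\sum_aq_aw_a$ for linear forms $w_a(y)$ which satisfy
\begin{equation}\label{weq}
\sum_{a=1}^{\rho}q_{a,ij}\,w_a(P_{ij})=0\qquad(i\in A,\ j\in B).
\end{equation}
In each case $\rho$ is at most the dimension of the Segre variety $\Pi_A\times\Pi_B$. A general linear space of codimension $\rho$ is therefore spanned by its intersection with that variety \cite[Proposition 18.10]{H}. So the $q_a$ span a general space of $\rho$ bilinear forms, and we may bound the rank of \eqref{weq} from below by specializing them.

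Divide $A\times B$ into $\rho$ parts, and let $q_a$ be the sum of the monomials in the $a$th part. Then \eqref{weq} says that $w_a$ vanishes at the points $P_{ij}$ of that part. In case $(3,3)$ use three perfect matchings. In case $(3,2)$, with $A=\{1,2,3\}$ and $B=\{4,5\}$, use $\{14,24,35\}$ and $\{15,25,34\}$. In case $(2,2)$ with $\rho=1$ there is a single part. In these cases the points of each part span the plane, so $T=0$. In case $(2,2)$ with $\rho=2$ use two parts of size two, which leaves a space of dimension $2$. This last case occurs only when $s'<c'$.
\end{proof}

\begin{theorem}\label{quadrics}
The space $E_{n,2}$ interpolates for all $n$.
\end{theorem}

\begin{proof}
We use induction on $n$, and may assume $n\geq3$. Let $c:=c(n,2)$ and $s\in\{\lfloor c\rfloor,\lceil c\rceil\}$. Put $s':=s-(2m+4)$, so that $c-s=c'-s'$. Take $\X=\X'\cup\X''$ with $\X'$ as in Lemma \ref{blocks}. Restricting to $\Pi$ and applying the two lemmas, we get
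\[
\dim E_{n,2}(\X)\leq\dim E_{n-3,2}(\X')+3(c'-s')_+=n(c-s)_+.\qedhere
\]
\end{proof}

\section{The Ideal Generation Conjecture}

We call a zero $p$ of $\sigma=\sum f_j\,dx_j\in E_{n,d}$ \emph{degenerate} if the differentials of $f_0,\ldots,f_n$ at $p$ span a space of dimension less than $n$. This is a closed condition on $(p,\sigma)$. A zero that is not isolated is degenerate.

\begin{lemma}\label{degenerate}
Suppose that $\dim E_{n,d}(\X)=w>n(c(n,d)-s)_+$ for general $\X$ with $s$ points. Then for every $s$-tuple $\X$, the forms in $E_{n,d}(\X)$ that have a degenerate zero at each point of $\X$ make up a cone of dimension at least $w$.
\end{lemma}

\begin{proof}
Let $U\subseteq(\pr^n)^s$ be the open set where $\dim E_{n,d}(\X)=w$. The pairs $(\X,[\sigma])$ with $\X\in U$ and $0\neq\sigma\in E_{n,d}(\X)$ form a projective bundle $\mathcal B$ over $U$. It is irreducible, of dimension $ns+w-1>\dim\pr(E_{n,d})$. So the fibres of $\mathcal B\to\pr(E_{n,d})$ have positive dimension at every point. Hence, for each $(\X,[\sigma])\in\mathcal B$, some point of $\X$ is a non-isolated zero of $\sigma$, and so a degenerate one.

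By irreducibility there is an index $i$ such that the $i$th point is a degenerate zero throughout $\mathcal B$. By symmetry this holds for every $i$, and so it holds on the closure of $\mathcal B$ in $(\pr^n)^s\times\pr(E_{n,d})$. This closure maps onto $(\pr^n)^s$, and all its fibres have dimension at least $w-1$.
\end{proof}

The next lemma measures how many conditions degeneracy imposes.

\begin{lemma}\label{codim}
Let $e\geq2$, and let $\Y\subseteq\pr^n$ be a general set of at least $n+1$ points. Suppose that $\Lambda:=(I_{\Y})_e$ has dimension $\alpha\geq n$. Let $\Sigma\subseteq\Lambda^n$ be the closed cone of tuples $(g_1,\ldots,g_n)$ whose differentials are linearly dependent at every point of $\Y$. Then $\Sigma$ has codimension at least $\min\{n,\alpha-n+1\}$.
\end{lemma}

\begin{proof}
For $q\in\Y$ let $\Lambda_q\subseteq\Lambda$ consist of the forms singular at $q$. On forms of degree $e$, one singular point imposes $n+1$ conditions and two impose at least $2n+1$. The other points of $\Y$ are general, so
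\[
\dim\Lambda_q=\alpha-n,\qquad\dim(\Lambda_q\cap\Lambda_{q'})\leq\delta:=(\alpha-2n+1)_+\quad\text{for }q\neq q'.
\]

View $g\in\Sigma$ as a linear map $\kk^n\to\Lambda$. For each $q\in\Y$ there is a vector $v_q\neq0$ with $g(v_q)\in\Lambda_q$. Since $|\Y|>n$, these vectors contain a minimal dependent set. After rescaling, we obtain distinct points $q_0,\ldots,q_m$ with $m\geq1$, and vectors $v_0,\ldots,v_m$, such that
\[
v_0+\cdots+v_m=0,\qquad v_1,\ldots,v_m\text{ are independent},\qquad g(v_a)\in\Lambda_{q_a}\text{ for all }a.
\]

There are finitely many choices of $q_0,\ldots,q_m$, and we count parameters for each. The tuple $(v_1,\ldots,v_m)$, up to a common scalar, depends on $mn-1$ parameters. The forms $g(v_2),\ldots,g(v_m)$ depend on $(m-1)(\alpha-n)$. Then $g(v_1)$ is determined modulo $\Lambda_{q_0}\cap\Lambda_{q_1}$. The values of $g$ on a complement of the span of the $v_a$ depend on $(n-m)\alpha$ parameters. Therefore
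\[
\dim\Sigma\leq mn-1+(m-1)(\alpha-n)+\delta+(n-m)\alpha=n\alpha-(\alpha-n+1-\delta).
\]
Finally, $\alpha-n+1-\delta=\min\{n,\alpha-n+1\}$.
\end{proof}

Fix $n\geq2$ and $d\geq3$. Put $c:=c(n,d)$, $c':=c(n-1,d)$ and $M:=\binom{n+d-1}{n}$. For $s\in\{\lfloor c\rfloor,\lceil c\rceil\}$ define the integers
\[
s':=\lceil c'\rceil,\qquad s'':=s-s',\qquad\alpha:=M-s'',\qquad\kappa:=(n-1)(s'-c').
\]
Here $0\leq\kappa\leq n-2$, and $\kappa$ is the number of conditions that we shall waste.

\begin{lemma}\label{numbers}
With this notation:
\begin{enumerate}
\item[$(i)$] $n\alpha-s'=n(c-s)+\kappa$;
\item[$(ii)$] $\alpha>0$ and $s''\geq c(n,d-1)\geq n+1$;
\item[$(iii)$] if $\kappa>0$ and $(n,d)\neq(5,3)$, then $\alpha\geq n-1+\kappa$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $c'=nM/(d+1)$ and $c-c'=dM/(d+1)$. Hence
\[
\alpha=\frac{M}{d+1}+\eta,\qquad\text{where}\quad\eta:=(c-s)+(s'-c').
\]
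This gives $(i)$. Since $nc$ and $(n-1)c'$ are integers, $-1<\eta\leq\frac{n-1}{n}+\frac{n-2}{n-1}$. As $M\geq d+1$, we get $\alpha>0$.

Clearly $c(n,d-1)\geq c(n,2)\geq n+1$. The inequality $s''\geq c(n,d-1)=M-M/d$ is equivalent to
\[
\eta\leq\psi:=\frac{M}{d(d+1)}=\frac{(d+2)(d+3)\cdots(d+n-1)}{n!}.
\]
For $n=2$ the product is empty and $\eta\leq\frac12=\psi$. The number $\psi$ is nondecreasing in $d$. For $n=3$ and $d\geq5$ we have $\eta\leq\frac76\leq\psi$. For $n=4$ and $d\geq4$, and for $n=5$, we have $\eta<\frac74\leq\psi$. For $n\geq6$ we have $\eta<2<\psi$. In the remaining cases $(n,d)=(3,3),(3,4),(4,3)$, the pair $(c,c')$ is $(15,\frac{15}{2})$, $(28,12)$, $(\frac{105}{4},15)$, so $\eta\leq\frac12\leq\psi$. This proves $(ii)$.

In $(iii)$ we have $n\geq3$. If $M/(d+1)\geq2n-3$, then $\alpha\geq2n-3\geq n-1+\kappa$. The number $M/(d+1)=d\psi$ increases with $d$. It equals $\frac15\binom{n+3}{3}$ for $d=4$ and $\frac18(n+1)(n+2)$ for $d=3$. So it is at least $2n-3$ if $d\geq4$, or if $d=3$ and $n\geq11$. For $d=3$ and $n\leq10$, the number $c'=n(n+1)(n+2)/8$ is an integer unless $n=3,5,9$. For $n=3$ and $n=9$ we find $(\alpha,\kappa)=(3,1)$ and $(14,2)$.
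\end{proof}

\begin{theorem}\label{main}
The space $E_{n,d}$ interpolates for all $n\geq1$ and $d\geq2$.
\end{theorem}

\begin{proof}
The cases $n=1$ and $d=2$ are done. Let $n\geq2$ and $d\geq3$, and assume that $E_{n-1,d}$ and $E_{n,d-1}$ interpolate. Let $H:=\{x_0=0\}$. For forms $g=(g_1,\ldots,g_n)$ of degree $d-1$, put
\[
\sigma_g:=\sum_{j=1}^ng_j\,(x_0\,dx_j-x_j\,dx_0),\qquad\bar g:=\sum_{j=1}^nx_jg_j\Big|_H.
\]
The $\sigma_g$ are exactly the elements of $E_{n,d}$ whose restriction to $H$ is zero. At a point of $H$, the form $\sigma_g$ vanishes if and only if $\bar g$ does. At a point off $H$, it vanishes if and only if all the $g_j$ do.

We shall use the following fact.
\begin{quote}
$(*)$ If $\X''$ misses $H$ and $E_{n,d-1}(\X'')=0$, then $g\mapsto\bar g$ is injective on $\Lambda^n$, where $\Lambda:=(I_{\X''})_{d-1}$.
\end{quote}
Indeed, $\bar g=0$ means that $\sum_{j\geq1}x_jg_j=-x_0g_0$ for some form $g_0$. This form vanishes on $\X''$, so $\sum_{j\geq0}g_j\,dx_j\in E_{n,d-1}(\X'')=0$.

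\emph{Case 1: $(n,d)\neq(5,3)$.} Let $s\in\{\lfloor c\rfloor,\lceil c\rceil\}$, and let $\X''$ be a general set of $s''$ points of $\pr^n$. By Lemma \ref{numbers}$(ii)$ and induction, $\dim\Lambda=\alpha$ and $(*)$ applies. If $\kappa=0$, put $\Sigma:=\Lambda^n$. If $\kappa>0$, let $\Sigma$ be the cone of Lemma \ref{codim} for $\Y=\X''$. In either case $\dim\Sigma\leq n\alpha-\kappa$, by Lemmas \ref{codim} and \ref{numbers}$(iii)$.

Now choose a general set $\X'$ of $s'$ points of $H$, and put $\X:=\X'\cup\X''$. By induction $E_{n-1,d}(\X')=0$, so
\[
E_{n,d}(\X)=\{\sigma_g\mid g\in\Lambda^n,\ \bar g\text{ vanishes on }\X'\}.
\]
If $\sigma_g$ has a degenerate zero at each point of $\X''$, then $g\in\Sigma$, because $x_0$ is nonzero at those points. By $(*)$ we may regard $\Lambda^n$ as a space of forms on $H$ and apply Lemma \ref{cone}. It shows that the elements of $E_{n,d}(\X)$ with a degenerate zero at every point of $\X$ form a cone of dimension at most
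\[
(\dim\Sigma-s')_+\leq(n\alpha-\kappa-s')_+=n(c-s)_+.
\]
By Lemma \ref{degenerate}, a general set of $s$ points has the expected number of syzygies.

\emph{Case 2: $(n,d)=(5,3)$.} Here $c=42$ and $c'=105/4$. We need one set $\X$ of $42$ points with $E_{5,3}(\X)=0$. In this case we fix coordinate vectors for all points.

Let $\X'$ be a general set of $26$ points of $H$. By induction $E_{4,3}(\X')$ is spanned by one nonzero form $\sigma'=\sum_{j=1}^5f_j'\,dx_j$ in the variables $x_1,\ldots,x_5$. For $p\in\X'$ put $F_p:=\sum_jx_j(p)f_j'$. Since $\X'$ spans $H$, some $F_p$ is nonzero, and by symmetry all of them are. Fix $p\in\X'$.

Let $\Y$ be a general set of $16$ points of $\pr^5$. It lies on five independent quadrics, and no nonzero combination of them is singular at a point of $\Y$. So each point of $\Y$ is a simple isolated point of their intersection. By B\'ezout's theorem the intersection contains a point $o\notin\Y$. No line through $o$ contains two points of $\Y$, since such a line would lie on all five quadrics. There are scalars $\mu_q$, not all zero, with $h(o)=\sum_{q\in\Y}\mu_qh(q)$ for every quadric $h$.

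Put $\X'':=\gamma\Y$, where $\gamma$ is general among the elements of $GL_6$ with $\gamma o=p$. Then $\X''$ misses $H$, and $(*)$ applies because $16\geq c(5,2)=14$. Moreover
\begin{equation}\label{pole}
\sum_{q\in\Y}\mu_q\frac{F_p(\gamma q)}{x_0(\gamma q)}\neq0.
\end{equation}
To see this, choose $q$ with $\mu_q\neq0$ and let $\gamma q$ tend to a general point of $H$. The other points of $\gamma\Y$ can be kept off $H$, so the left side has a pole. Finally, the $25$ points of $\X'\setminus\{p\}$ are general with respect to $\gamma$, and $\dim\Lambda^5=25$. So, by $(*)$, no nonzero $g\in\Lambda^5$ has $\bar g$ vanishing on them. All these conditions are open, so they hold simultaneously for a general choice of $\X'\setminus\{p\}$ and $\gamma$.

Now let $\sigma\in E_{5,3}(\X'\cup\X'')$, and write $\sigma=\theta\sigma'+\sigma_g$ with $\theta\in\kk$. Vanishing on $\X''$ gives $g_j(\gamma q)=-\theta f_j'(\gamma q)/x_0(\gamma q)$. Vanishing at $p$ gives
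\[
0=\bar g(p)=\sum_jx_j(p)\sum_{q\in\Y}\mu_qg_j(\gamma q)=-\theta\sum_{q\in\Y}\mu_q\frac{F_p(\gamma q)}{x_0(\gamma q)}.
\]
So $\theta=0$ by \eqref{pole}. Then $g\in\Lambda^5$ and $\bar g$ vanishes on $\X'$, so $g=0$.
\end{proof}

\begin{corollary}\label{igccor}
Let $\X$ be a general set of $s>n$ points in $\pr^n$. Then $\nu(\Ix)=v(s;n)$; that is, \eqref{igc} holds.
\end{corollary}

\begin{proof}
Since $s\geq n+1$, the initial degree $d$ of $\Ix$ is at least $2$. The dimension of the source of $R_1\otimes(\Ix)_d\to(\Ix)_{d+1}$ minus that of its target is $n(c(n,d)-s)$. By Theorem \ref{main} the kernel has dimension $n(c(n,d)-s)_+$, so the map has maximal rank. Also $n\,c(n,d)=d\binom{n+d}{d+1}$.
\end{proof}

\section{On multiplication maps in multi-projective space}

Let $U$ be a finite dimensional space of polynomial functions on an affine space $\mathbb A$. We regard $E_{n,d}\otimes U$ as a space of sections of a bundle of rank $n$ on $\pr^n\times\mathbb A$.

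\begin{lemma}\label{product}
If $d\geq2$, then $E_{n,d}\otimes U$ interpolates.
\end{lemma}

\begin{proof}
Write $E=E_{n,d}$ and use induction on $\dim U$. Choose $y\in\mathbb A$ such that the functions in $U$ vanishing at $y$ form a hyperplane $U_0$. By induction there is a set $\X_1$ of $\lfloor\dim(E\otimes U_0)/n\rfloor$ points such that $A:=(E\otimes U_0)(\X_1)$ has the expected dimension $a<n$, and no nonzero element of $A$ vanishes at a general point. Fix a point $o=(p,y)$. Along a general line through $o$, the values of $A$ form $a$-dimensional subspaces of the fibres, away from finitely many points. Let $A_o$ be their limit in the fibre at $o$.

By Theorem \ref{main} there is a set $\X_2\subseteq\pr^n\times\{y\}$ of $\lfloor c(n,d)\rfloor$ points such that $B:=E(\X_2)$ has the expected dimension $b<n$ and maps injectively to the fibre at $o$. Call its image $B_o$. The stabilizer of $p$ in $GL_{n+1}$ acts on this fibre as the full linear group. So, after moving $\X_2$, we may assume that $\dim(A_o+B_o)=\min\{n,a+b\}$.

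Put $\W:=(E\otimes U)(\X_1\cup\X_2)$. Restriction to $\pr^n\times\{y\}$ maps $\W$ to $B$ with kernel $A$. It is onto, since $\dim\W\geq a+b$. Hence, at points of the line near $o$, the values of $\W$ span a space of dimension at least $\dim(A_o+B_o)$. A general point $q$ therefore imposes $\min\{n,a+b\}$ conditions on $\W$. The space $\W(q)$ meets $A$ trivially, so it embeds in $B$, and no nonzero element of it vanishes at $o$. Thus $\X_1\cup\X_2$, $\X_1\cup\X_2\cup\{q\}$ and $\X_1\cup\X_2\cup\{q,o\}$ all give the expected dimension. Since $0\leq a+b<2n$, this suffices.
\end{proof}

The space $E_{n,1}$ consists of the alternating forms on $\kk^{n+1}$. It does not interpolate for $n\geq3$, so it needs separate treatment. The degeneration in the next proof is of the kind used by Draisma \cite{D}.

\begin{lemma}\label{linear}
Let $U$ be spanned by $u$ monomials in the coordinates $y_1,y_2,\ldots$ of $\mathbb A$.
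\begin{enumerate}
\item[$(i)$] No nonzero element of $E_{n,1}\otimes U$ vanishes at $(n+1)\lceil u/2\rceil$ general points.
\item[$(ii)$] If $u$ is even, or if $U$ contains $1,y_1,y_2$, then $E_{n,1}\otimes U$ interpolates.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $E=E_{n,1}$. An element of $E\otimes U$ is a family of alternating forms $\omega_y$, and it vanishes at $(p,y)$ when $\omega_y(p,\cdot)=0$.

First let $u\leq2$. Take the $n+1$ coordinate points of $\pr^n$, paired with general points of $\mathbb A$. If $\omega$ vanishes there, each entry of its matrix is an element of $U$ with two general zeros, so $\omega=0$. When $u=2$ we have $\dim(E\otimes U)=n(n+1)$, so evaluation at these points is an isomorphism.

Now let $u>2$. Give the $y_i$ positive integer weights $w_i$ such that the monomials of $U$ have distinct weights. If $U$ contains $1,y_1,y_2$, arrange that these three are the lightest. Write $U=U_1\oplus U_2$, where $U_1$ is spanned by the two heaviest monomials and $U_2$ by the rest. Choose a set $\X_1$ of $n+1$ points as above for $U_1$, and let $\X_1^\tau$ be its image under $y_i\mapsto\tau^{-w_i}y_i$. Then $(E\otimes U)(\X_1^\tau)$ is the graph of a linear map $E\otimes U_2\to E\otimes U_1$, and this map tends to zero as $\tau\to0$. So for any $\X_2$ and general $\tau$,
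\[
\dim(E\otimes U)(\X_1^\tau\cup\X_2)\leq\dim(E\otimes U_2)(\X_2).
\]
By induction this proves $(i)$, and it reduces $(ii)$ to the case $U=\langle1,y_1,y_2\rangle$. In that case $\dim(E\otimes U)/n=3(n+1)/2$.

Split $\kk^{n+1}$ as a direct sum of planes and at most one line. For each plane take three general points $(p,y)$ with $p$ in that plane. For the line take one or two such points. The conditions on $\omega$ split according to the blocks of its matrix. A diagonal block is given by an element of $U$ with three general zeros, so it vanishes.

The block $T(y)$ between two planes is a $2\times2$ matrix. Its left kernel is prescribed to contain a given vector at three points $y$, and its right kernel at three others. So $\det T$ has degree at most two and six general zeros in the $(y_1,y_2)$-plane, whence $\det T=0$. If $T\neq0$ then, up to transposition, $T=a\,b(y)^{t}$ with $a$ a constant vector. The vector $a$ annihilates at most one of the three prescribed left vectors, so $b$ vanishes at two of the corresponding points $y$. Thus $b$ is a constant vector times the equation of the line through those two points. That line misses the other three points $y$, so the constant vector annihilates all three prescribed right vectors. This is impossible, and so $T=0$.

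The block between a plane and the line lies in a space of dimension $6$. The points for the line cut this down to dimension $4$ or $2$. The three general points for the plane impose one linear condition each, leaving dimension $1$ or $0$. So the total dimension is $n/2$ if $n$ is even and we use $\lfloor3(n+1)/2\rfloor$ points, and it is $0$ otherwise. These are the expected values.
\end{proof}

\begin{theorem}\label{multi}
Let $\X$ be a general set of $s>\max\{n_1,\ldots,n_k\}$ points in $\pnk$. For every $\bi\in\D$ and every $l$, the map
\[
R_{e_l}\otimes(\Ix)_{\bi}\longrightarrow(\Ix)_{\bi+e_l}
\]
has maximal rank. In particular, $\beta_{\bj}=(\chi_{\bj})_+$ for all $\bj\in\DD$ with $|L_{\bj}|=1$.
\end{theorem}

\begin{proof}
Put $n=n_l$, $d=i_l$ and $U=R_{\bi-de_l}$. Dehomogenize, so that $U$ is a space of polynomials on the product of the standard affine charts of the other factors. The kernel of the map is $(E_{n,d}\otimes U)(\X)$. The dimension of its source minus that of its target is $\dim(E_{n,d}\otimes U)-ns$. So it suffices to show that $E_{n,d}\otimes U$ interpolates, or that the kernel is zero.

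If $d=0$, the kernel is zero. If $d\geq2$, use Lemma \ref{product}. Let $d=1$. Then $u:=\dim U\geq2$, because $N(e_l)\leq s$. Lemma \ref{linear}$(ii)$ applies unless $u$ is odd and $U$ consists of the forms of degree $u-1$ on a single factor $\pr^{n_h}=\pr^1$. In that case $u\geq3$, and the minimality of $\bi$ gives
\[
s\geq N(\bi-e_h)=(n+1)(u-1)\geq(n+1)\lceil u/2\rceil.
\]
So the kernel is zero by Lemma \ref{linear}$(i)$.
\end{proof}

\section{On equality in the lower bound}

It remains to consider the degrees $\bj\in\DD$ with $|L_{\bj}|\geq2$. Put
\[
C:=k\binom{n_1+\cdots+n_k+k-1}{2}.
\]
The next proof adapts the stationarity argument of \AA dlandsvik \cite{A}, Nenashev \cite{N}, and Blomenhofer and Casarotti \cite{BC}. Our space of sections is a reducible representation, so we must also examine the invariant subbundles.

\begin{theorem}\label{window}
Let $\X$ be a general set of $s>\max\{n_1,\ldots,n_k\}$ points in $\pnk$, and let $\bj\in\DD$. If $\beta_{\bj}\neq(\chi_{\bj})_+$, then
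\[
|L_{\bj}|\geq2,\qquad|\chi_{\bj}|\leq C,\qquad\text{and}\qquad\beta_{\bj}\leq C.
\]
\end{theorem}

\begin{proof}
The first assertion is Theorem \ref{multi}. For a nonempty set $L\subseteq L_{\bj}$ put
\[
\V_L:=\ker\Bigl(\bigoplus_{l\in L}R_{e_l}\otimes R_{\bj-e_l}\to R_{\bj}\Bigr).
\]
This is a space of sections of a homogeneous bundle of rank $r:=\sum_{l\in L}(n_l+1)-1$. After choosing coordinate vectors, the fibre at $p=(p_1,\ldots,p_k)$ is the space of $(\varphi_l)\in\bigoplus_{l\in L}R_{e_l}$ with $\sum\varphi_l(p_l)=0$.

Let $\X_0\subset\X_1\subset\cdots$ be general sets with $|\X_t|=t$ and $\X_s=\X$. Put $r_t:=\dim\V_L(\X_t)-\dim\V_L(\X_{t+1})$, so that $r\geq r_0\geq r_1\geq\cdots$. Let $z_L$ and $\beta_L$ be the dimensions of the kernel and cokernel of $\Psi_{\bj}$ restricted to the summands indexed by $L$. Counting dimensions gives
\[
z_L=\dim\V_L(\X_s),\qquad\beta_L=\sum_{t<s}(r-r_t).
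\]

\noindent\emph{Claim.} If $0<r_t=r_{t+1}<r$, then $t>s$, and $\V_L(\X_t)\subseteq\V_{L'}$ for some nonempty $L'\subsetneq L$.

\smallskip
\noindent\emph{Proof of the Claim.} Fix $p$, and let $F_p$ be the space of values of $\V_L(\X_t)$ at $p$. Since $r_t=r_{t+1}$, it does not change when a general point is added to $\X_t$. So it does not change when a point of $\X_t$ is replaced by a general one. Replacing the points one at a time, we see that $F_p$ does not depend on the general set $\X_t$. The spaces $F_p$ therefore form a subbundle $F$ of rank $r_t$, invariant under $\prod GL_{n_l+1}$.

Let $L'$ be the set of $l$ such that some element of $F_p$ has $\varphi_l\neq0$. Acting by the stabilizer of the vector $p_l$ and taking differences, we find that $F_p$ contains all linear forms vanishing at $p_l$, in each summand $l\in L'$. Hence $F$ is defined by the conditions $\varphi_l=0$ for $l\notin L'$, and $(\varphi_l(p_l))_{l\in L'}\in Z$. Here $Z$ is a fixed subspace of the hyperplane in $\kk^{L'}$ where the coordinates sum to zero. Let $\gamma$ be its codimension in that hyperplane, and let $\V_F\subseteq\V_L$ consist of the sections of $F$. Then
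\[
r-r_t=\sum_{l\in L\setminus L'}(n_l+1)+\gamma,\qquad
\dim\V_L/\V_F=\sum_{l\in L\setminus L'}(n_l+1)N(\bj-e_l)+\gamma N(\bj).
\]

We have $\V_L(\X_t)=\V_F(\X_t)$, and this space spans $F$ at a general point. So each point of $\X_t$ imposes $r_t$ conditions on $\V_F$, and $\dim\V_F-tr_t=\dim\V_L(\X_t)\geq\dim\V_L-tr$. That is,
\[
\sum_{l\in L\setminus L'}(n_l+1)\bigl(N(\bj-e_l)-t\bigr)+\gamma\bigl(N(\bj)-t\bigr)\leq0.
\]
Now $t<N(\bj)$ because $\V_L(\X_t)\neq0$. Since $r_t<r$, there must be an $l\in L\setminus L'$ with $t\geq N(\bj-e_l)>s$. This proves the Claim.

\smallskip
We next show, by induction on $|L|$, that $\beta_L>0$ implies $z_L\leq|L|\binom r2$. If $\beta_L>0$, then $r_s<r$. Let $t\geq s$ be least with $r_t=r_{t+1}$. Then
\[
z_L=r_s+\cdots+r_{t-1}+\dim\V_L(\X_t)\leq\binom r2+\dim\V_L(\X_t).
\]
By the Claim, the last term is either zero or at most $z_{L'}$ for some $L'\subsetneq L$. Since $\beta_{L'}\geq\beta_L>0$, the induction hypothesis applies.

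Finally take $L=L_{\bj}$, so that $\beta_{\bj}=\beta_L$ and $\chi_{\bj}=\beta_L-z_L$. Our hypothesis means that $\beta_L$ and $z_L$ are both positive. We have just shown that $z_L\leq C$. Since $r_s>0$, the Claim shows that the numbers $r_t<r$ with $t<s$ are distinct and positive. Hence $\beta_L\leq\binom r2\leq C$, and the theorem follows.
\end{proof}

\begin{corollary}\label{density}
Fix $n_1,\ldots,n_k$, at most one of which equals $1$. Then $\nu(\Ix)=v(s;n_1,\ldots,n_k)$ for $s$ general points, for all but $O\bigl(S^{k/(k+1)}(\log S)^{k-1}\bigr)$ of the integers $s\leq S$.
\end{corollary}

\begin{proof}
Suppose that equality fails for $s$, and let $\bj\in\DD$ be a degree with $\beta_{\bj}\neq(\chi_{\bj})_+$. For fixed $\bj$ and $L_{\bj}$, the number $\chi_{\bj}$ is a nonconstant linear function of $s$. By Theorem \ref{window}, each $\bj$ therefore accounts for a bounded number of values of $s$. It remains to count the possible $\bj$.

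Put $D:=N(\bj)-s$ and $\phi_h:=N(\bj)-N(\bj-e_h)=N(\bj)\,n_h/(n_h+j_h)$. Then $h\in L_{\bj}$ exactly when $\phi_h<D$. For such $h$, the inequality $\chi_{\bj}\geq-C$ gives $2(D-\phi_h)\leq D+C$. Hence $D\leq(C+2)\phi_h$ for every $h$.

Since $|L_{\bj}|\geq2$, we can choose $l\in L_{\bj}$ with $n_l\geq2$. Then $\phi_l<(C+2)\phi_h$, so $j_h+1=O(j_l+1)$ for every $h$. Put $P:=\prod_h(j_h+1)$. We have $N(\bj)\geq\frac12(j_l+1)P$. Also $N(\bj)=O(s)$, because $N(\bj-e_l-e_h)\leq s$ for all $h$. Thus $P^{1+1/k}=O(S)$. The number of $\bj$ with $P\leq T$ is $O(T(\log T)^{k-1})$, and the result follows.
\end{proof}

Equality always holds in $\pr^1\times\pr^1$ \cite[Theorem 5.4]{VT}. So in every product of two projective spaces it holds for a set of $s$ of density one.

The conclusion of Theorem \ref{window} cannot be strengthened to $\beta_{\bj}=(\chi_{\bj})_+$ for all $\bj$. In \cite{VT} the following result was proved for $n=1$ and observed by computer for $n\leq7$.

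\begin{theorem}\label{exception}
Let $n\geq1$, and let $\X$ be any set of $2n+1$ points in generic position in $\pr^1\times\pr^n\times\pr^n$. Then $\nu(\Ix)>v(2n+1;1,n,n)$.
\end{theorem}

\begin{proof}
The degree $\bj=(1,1,1)$ lies in $\DD$, with $L_{\bj}=\{1,2,3\}$. The pieces of $\Ix$ in degrees $(1,1,0)$, $(1,0,1)$ and $(0,1,1)$ have dimensions $1$, $1$ and $n^2$. So
\[
\chi_{\bj}=2(n+1)^2-(2n+1)-2(n+1)-2n^2=-1.
\]
It suffices to show that $\dim\ker\Psi_{\bj}\geq2$, for then $\beta_{\bj}\geq1$. By semicontinuity we may assume that $\X$ is general.

Let $F=x_0a_0+x_1a_1$ and $G=x_0b_0+x_1b_1$ span the first two pieces. Here the $a_i$ and the $b_i$ are linear forms on the second and third factor, respectively. The forms $a_0,a_1$ are independent, since a product of two linear forms on $\pr^1\times\pr^n$ vanishes at no more than $n+1$ points of a general set. Put $\Delta:=a_0b_1-a_1b_0$. Then
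\[
b_1F-a_1G-x_0\Delta=0\qquad\text{and}\qquad b_0F-a_0G+x_1\Delta=0.
\]
These identities show that $\Delta$ vanishes on $\X$. They therefore give two elements of $\ker\Psi_{\bj}$, which are independent because $a_0$ and $a_1$ are.
\end{proof}

We end with the part of \cite[Question 5.8]{VT} that our results leave open.

\begin{question}
Let $\X$ be general, and let $\bj\in\DD$ satisfy $|L_{\bj}|\geq2$ and $|\chi_{\bj}|\leq C$. Is $\beta_{\bj}=(\chi_{\bj})_+$, unless the projection of $\X$ to the factors with $j_l>0$ is the example of Theorem \ref{exception} and the nonzero entries of $\bj$ are $(1,1,1)$?
\end{question}

\end{document}
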